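# Superconducting ground states of the two-dimensional Hubbard model at every attractive coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the attractive Hubbard model on the square lattice has superconducting ground states at low density, for every negative value of the on-site coupling. The hopping is between nearest neighbors, and no other interaction is added. We establish off-diagonal long range order (ODLRO) and spontaneous $U(1)$-symmetry breaking (SSB), and we find the asymptotics of the order parameter, the density and the energy. The proof has two parts. An exact sum-of-squares identity at the pair binding threshold gives order on finite scales. A multi-scale argument based on the Lee–Yang property then carries this order to the whole lattice. Reflection positivity in space is not used.

## 1 Introduction

### 1.1 Introductory remarks

The theory of Bardeen, Cooper and Schrieffer [BCS] predicts that an arbitrarily weak attraction can make electrons superconducting. SSB and ODLRO are understood for reduced BCS interactions, which have infinite range; see Bru and de Siqueira Pedra [BP]. Kashima [K] proved both for the reduced model in an imaginary magnetic field. For a short range attraction the problem is different, because the phase of the pairs fluctuates on every length scale.

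The basic short range model is the attractive Hubbard model. On bipartite lattices with unequal sublattices, Shen and Qiu [SQ] deduced ODLRO from Lieb's theorem [L]. Koma [Ko] obtained it by reflection positivity for a model with flux $\pi$ and added pair hopping. On $\mathbb Z^d$ the strongest result known to us is due to Mishra and Senthilkumar [MS]. They prove ODLRO for $d\ge2$ at half filling and sufficiently large $|U|$, by comparison with the Heisenberg antiferromagnet. For $d=2$ their input is computer-assisted.

Here we treat $\mathbb Z^2$ for **every** $U<0$, away from half filling. In two dimensions two electrons always form a bound state, and at low density the pairs are expected to condense [RDS]. The order cannot survive at positive temperature [KT], so we consider ground states.

The main difficulty is that energy estimates have finite accuracy, which limits the length scale on which they give order. We overcome it as follows. Suppose that block averages of the pair field have almost constant modulus. Then the Lee–Yang property turns a crude bound on their phase differences into a much better bound. The price is a controlled loss in the strength of the test fields, and the growth of the blocks compensates for it. Errors in the modulus do not accumulate, because at each step we recover the modulus from a sparse set of the smallest blocks.

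Several ingredients come from earlier work.

- The Lee–Yang property in a pairing field was proved by Rayudu, Misawa, Zhao and Takahashi [RMZT]. A real-stability version appears in [MS, Lemma 2.3]. We give a short proof of the form we need.
- Multi-scale bounds for many blocks at once, obtained by exponential tilts, are used in [MS]. Stable polynomials and sparse test sets are used for the Heisenberg ferromagnet in [O].
- Lemma 2.1 adapts the known representation of KMS-symmetric Dirichlet forms by squares of twisted commutators [VW, CKG].
- The energy asymptotics follow the pattern of Lieb and Yngvason [LY] for bosons.

Section 2 rewrites the Hamiltonian. Section 3 derives local energy inequalities, and Section 4 converts them into bounds on a generating function. Section 5 contains the multi-scale argument. Appendix A proves an inequality for stable polynomials.

### 1.2 The model and the main results

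Let $\Gamma=(\mathbb Z/L\mathbb Z)^2$, where $L$ is a power of $2$. Let $e$ be the hopping operator with symbol $e(k)=4-2\cos k_1-2\cos k_2$. For $U<0$ put $g=|U|$ and
$$
H=\sum_{y,z,\sigma}(e-\mu)(y,z)\,c^*_{y\sigma}c_{z\sigma}-g\sum_y n_{y\uparrow}n_{y\downarrow}.
$$
This operator acts on the full Fermionic Fock space. Write $n_y=n_{y\uparrow}+n_{y\downarrow}$, $\Delta_y=c_{y\downarrow}c_{y\uparrow}$ and $\bar\Delta=L^{-2}\sum_y\Delta_y$.

Let $\int dk$ be the normalized integral over $[-\pi,\pi]^2$. For each $g>0$ there is a unique $\mu_c<0$ with
$$
\frac g2\int\frac{dk}{e(k)-\mu_c}=1 .
$$
Let $\varphi(k)$ be the positive multiple of $(e(k)-\mu_c)^{-1}$ with $\int\varphi^2dk=1$. Set
$$
\varphi_0=\int\varphi\,dk,\qquad \mathsf t=\frac12\int\varphi^2\cos k_1\,dk>0,\qquad
\nu=2(\mu-\mu_c),\qquad \rho=\frac{\nu\log(1/\nu)}{8\pi\mathsf t}.
$$

**Theorem 1.1.** *For every $U<0$ and $\epsilon\in(0,1)$ there is $\nu_0>0$ such that the following hold whenever $0<\nu<\nu_0$.*

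*(i) (ODLRO) There is $c_\nu>0$ such that, for all sufficiently large $L$, every normalized ground state $\psi_0$ of $H$ satisfies*
$$
\frac1{L^4}\sum_{y,z\in\Gamma}\langle\psi_0,\Delta_y^*\Delta_z\psi_0\rangle\ge c_\nu .
$$

*(ii) (SSB) Let $p_{\gamma,L}$ be the expectation of $\operatorname{Re}\bar\Delta$ in any ground state of $H-\gamma\sum_y(\Delta_y+\Delta_y^*)$. Then*
$$
(1-\epsilon)\varphi_0\sqrt\rho\le\liminf_{\gamma\downarrow0}\liminf_{L\to\infty}p_{\gamma,L}
\le\limsup_{\gamma\downarrow0}\limsup_{L\to\infty}p_{\gamma,L}\le(1+\epsilon)\varphi_0\sqrt\rho .
$$

*(iii) For large $L$, the electron density of every ground state is $2\rho$ and the ground state energy per site is $-\nu\rho/2$, both up to a relative error $\epsilon$.*

**Remark 1.2.** The threshold $\nu_0$ depends on $U$. The theorem concerns densities at which the mean distance between pairs is much larger than their size. It does not cover a fixed density as $U\to0$. The constant $c_\nu$ in (i) is not sharp.

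**Remark 1.3.** The substitution $c_{y\downarrow}\mapsto(-1)^{y_1+y_2}c^*_{y\downarrow}$ turns $H$ into the repulsive model at the particle-hole symmetric chemical potential, in a uniform magnetic field. Thus, for every repulsive coupling, its ground states have transverse Néel order in fields just below saturation.

## 2 Formulation

Constants $c,C>0$ depend only on $U$ and may change from line to line. The symbol $o(1)$ refers to $\nu\to0$ with all other parameters fixed, and $L$ is always chosen last. In the proofs $\mu_c,\varphi,\varphi_0$ are defined by momentum sums on the torus. These converge exponentially fast, and we omit errors exponentially small in $L$. Distances are measured in the maximum norm. We put $\xi=\nu^{-1/2}$, so that
$$
\frac\nu{2\rho}=\frac{2\pi\mathsf t}{\log\xi}.\tag{2.1}
$$

### 2.1 A sum of squares

Regard $\varphi$ as a convolution operator. For $|\operatorname{Re}z|\le1$ the kernel of $\varphi^z$ decays exponentially, with a prefactor $Ce^{|\operatorname{Im}z|/2}$. Both $\varphi$ and $\log\varphi$ have positive nearest-neighbor entries.

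Write $c_\sigma(f)=\sum_yf(y)c_{y\sigma}$ and $c^*_\sigma(f)=\sum_yf(y)c^*_{y\sigma}$. Define
$$
b_y=c_\downarrow(\varphi^{1/2}\delta_y)c_\uparrow(\varphi^{1/2}\delta_y),\qquad B^*=\sum_yb_y^*,\qquad
n^\sigma_y(z)=c^*_\sigma(\varphi^z\delta_y)c_\sigma(\varphi^{-z}\delta_y).
$$
For real $s$ put
$$
A_{y,s}=n_y^\uparrow(\tfrac12+is)-n_y^\downarrow(\tfrac12-is),\qquad
C^\uparrow_{y,s}=c_\uparrow(\varphi^{1/2-is}\delta_y)c_\uparrow(\varphi^{-1/2-is}\delta_y).
$$
Define $C^\downarrow_{y,s}$ in the same way with $\downarrow$ and $-s$. With $dp(s)=g\,ds/(2\cosh\pi s)$, set
$$
h_y=\int\Big(A_{y,s}^*A_{y,s}+\sum_\sigma C^{\sigma*}_{y,s}C^\sigma_{y,s}\Big)dp(s)\ge0 .
$$

**Lemma 2.1.** *We have $H=\sum_y(h_y-\nu n_y/2)$ and $[A_{y,s},B^*]=0$.*

*Proof.* Note that $n^\sigma_y(z)^*=n^\sigma_y(-\bar z)$. The mixed terms in $A^*A$ are minus the values of $n^\uparrow_y(z)n^\downarrow_y(-z)$ at $z=\pm\frac12+is$. By the Poisson formula for the strip, they integrate to $-gn_{y\uparrow}n_{y\downarrow}$. The anticommutation relations give
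$$
n^\uparrow_y(\tfrac12+is)^*n^\uparrow_y(\tfrac12+is)+C^{\uparrow*}_{y,s}C^\uparrow_{y,s}
=\varphi_0\,c^*_\uparrow(\varphi^{-1/2+is}\delta_y)c_\uparrow(\varphi^{-1/2-is}\delta_y),
$$
and likewise for $\downarrow$. After summation and integration this is the one-body operator $\frac g2\varphi_0\varphi^{-1}=e-\mu_c$.

Finally, both terms of $A_{y,s}$ have the same commutator with $B^*$, namely $c^*_\uparrow(\varphi^{1/2+is}\delta_y)c^*_\downarrow(\varphi^{1/2-is}\delta_y)$. ∎

### 2.2 Controlled operators

Let $\psi$ be a unit vector and $\langle O\rangle=\langle\psi,O\psi\rangle$. We write $\bar h_y$ for a local average $\sum_z\kappa(z)\langle h_{y+z}\rangle$. Here $\kappa\ge0$ has total mass at most $C$ and decays exponentially outside a radius independent of $\nu$.

A family $(O_y)$ is *quasi-local* if $O_y$ is a normal-ordered polynomial of bounded degree whose coefficients decay exponentially with the distance of the indices from $y$. It is *controlled* if $\|O_y\psi\|^2\le C\bar h_y$ for all $\psi$. Multiplication on the left by a bounded operator preserves control.

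**Lemma 2.2.** *The following families are controlled.*

*(i) Quasi-local families in which every monomial contains two annihilators of equal spin. This includes all monomials with three or more annihilators.*

*(ii) $P_y-\langle0|P_yB^*|0\rangle\,b_y$, for every quasi-local combination $P_y$ of operators $c_{z\downarrow}c_{z'\uparrow}$. Examples are $\nabla b_y$ and $\Delta_y-\varphi_0b_y$.*

*(iii) $c_{y\uparrow}-c^*_\downarrow(\varphi\delta_y)b_y$ and $c_{y\downarrow}+c^*_\uparrow(\varphi\delta_y)b_y$.*

*In particular, $\big|\,\|c_{y\sigma}\psi\|-\|b_y\psi\|\,\big|\le C\bar h_y^{1/2}$.*

*Proof.* Fix $s\in[0,1]$. Put $\alpha_{y\uparrow}=c_\uparrow(\varphi^{-1/2-is}\delta_y)$ and $\alpha^+_{y\uparrow}=c^*_\uparrow(\varphi^{1/2+is}\delta_y)$, and use $-s$ for $\downarrow$. These bounded operators satisfy the canonical anticommutation relations. The operators
$$
E_{yz}=\alpha^+_{y\uparrow}\alpha_{z\uparrow}-\alpha^+_{z\downarrow}\alpha_{y\downarrow}
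$$
have the commutation relations of matrix units. Moreover,
$$
A_{y,s}=E_{yy},\qquad
A_{y,s+s_1}=\sum_{z,z'}\varphi^{is_1}(z,y)\varphi^{-is_1}(z',y)E_{zz'},\qquad
C^\sigma_{y,s}=\sum_z\varphi(y,z)\alpha_{z\sigma}\alpha_{y\sigma}.
$$
We repeatedly use $\|[O,O']\psi\|\le\|O\|\|O'\psi\|+\|O'\|\|O\psi\|$.

Let $y'$ be a neighbor of $y$. For a fixed small $s_1>0$, the coefficient of $E_{yy'}$ in $A_{y,s+s_1}$ is nonzero. Commutators with $E_{yy}$ and $E_{y'y'}$ isolate this term. Bisecting by $E_{yz}=[E_{yy''},E_{y''z}]$ then bounds $\|E_{yz}\psi\|$ by nearby norms $\|A_{\cdot,s}\psi\|$ and $\|A_{\cdot,s+s_1}\psi\|$, with a constant polynomial in $|y-z|$.

The commutator of $C^\sigma_{y,s}$ with $E_{y'y'}$ isolates $\alpha_{y'\sigma}\alpha_{y\sigma}$. One further commutator gives $\alpha_{z\sigma}\alpha_{y\sigma}$ for any $z$.

Put $\beta_y=\alpha_{y\downarrow}\alpha_{y\uparrow}$. For $y\ne z$ we have
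$$
[\alpha_{y\downarrow}\alpha_{z\uparrow},E_{yy}]=-\alpha_{y\downarrow}\alpha_{z\uparrow},\qquad
[\alpha_{y\downarrow}\alpha_{z\uparrow},E_{zy}]=\beta_y-\beta_z .
$$
In each commutator one product ends with $E$, and the other ends with three annihilators. Both are therefore bounded as above. Also
$$
\alpha_{y\uparrow}-\alpha^+_{y\downarrow}\beta_y=\alpha_{y\uparrow}E_{yy},\qquad
\alpha_{y\downarrow}+\alpha^+_{y\uparrow}\beta_y=-\alpha_{y\downarrow}E_{yy}.
$$

Now expand the operators in (i)–(iii) in the $\alpha$'s, and use $\langle0|\beta_yB^*|0\rangle=\langle0|b_yB^*|0\rangle=1$. Exponential decay absorbs the polynomial constants. Integrating over $s\in[0,1]$ proves (i)–(iii). The last assertion follows from (iii), (i) and $\|\varphi\delta_y\|=1$. ∎

We also need the sharp constant for an isolated pair. At relative momentum $q$, the vector $\sum_ye^{iky}b_y^*|0\rangle$ has wave function $\varphi(k/2+q)^{1/2}\varphi(k/2-q)^{1/2}$. The kinetic energy there is $8-4\sum_i\cos(k_i/2)\cos q_i$. Both functions are even in $k$. Hence $K=\sum_yh_y$ maps this vector to one of size $O(|k|^2)$, and per site
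$$
1-Ce(k)\le(\text{squared norm})\le1,\qquad (\text{energy for }K)=\mathsf t\,e(k)+O(e(k)^2).\tag{2.2}
$$

**Lemma 2.3.** *For each $\epsilon>0$ there are a finitely supported probability kernel $\zeta$ and a radius $r$ with the following property. Let $\tilde b=\zeta*b$, and let $\Pi_y$ project onto configurations with no electron within distance $r$ of $y$. Then*
$$
\mathsf t\sum_{i=1}^2\|\Pi_y\nabla_i\tilde b_y\psi\|^2\le(\zeta*\langle h\rangle)_y+\epsilon\bar h_y .
$$

*Proof.* Define the quasi-local pair annihilators $P^i_{z,s}=\sum_y(y-z)_i[b_y,A^*_{z,s}]$, and put $J^i_z=\int P^i_{z,s}A_{z,s}\,dp(s)$. By (2.2) and reflection symmetry,
$$
\int\langle0|P^i_{z,s}P^{l*}_{z,s}|0\rangle\,dp(s)=\mathsf t\,\delta_{il}.
$$
Normal order $P^iP^{l*}$ and apply the Cauchy–Schwarz inequality. For $r$ large compared with $|y-z|$ this gives
$$
\sum_i\|\Pi_yJ^i_z\psi\|^2\le(\mathsf t+\epsilon)\langle h_z\rangle .
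$$

Write $J^i_z$ as a pair annihilator $j^i_z$ plus terms $c^*ccc$. After multiplication by $\Pi_y$, the latter terms are controlled with a constant that tends to zero as $r\to\infty$.

We have $\langle0|j^i_z=\sum_yy_i\langle0|b_yh_z$. The $O(|k|^2)$ bound above therefore gives $\sum_zj^i_z=0$. Hence $j^i=\sum_l\nabla_lP^{il}$ for some quasi-local, translation covariant pair annihilators $P^{il}$. Testing against $\sum_yy_lb_y^*|0\rangle$ gives $\langle0|P^{il}B^*|0\rangle=\mathsf t\delta_{il}$. By Lemma 2.2(ii), $j^i-\mathsf t\nabla_ib$ is a sum of lattice derivatives of controlled families. Convolution with the uniform kernel $\zeta$ on a large square makes this error arbitrarily small. Convexity of the squared norm finishes the proof. ∎

## 3 Estimation of the local energy

Let $T$ be a large power of $2$, and let $\ell$ be the power of $2$ in $(\xi/2T,\xi/T]$. Tile $\Gamma$ by *cells* of side $\ell$ and by *boxes* of side $T^2\ell$. The letter $\Omega$ denotes a union of boxes, and $|\Omega|$ is its number of cells. Put
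$$
M=\rho\ell^2,\qquad \hat H=\frac{H-E_0}{\nu M},\qquad I=\langle\hat H\rangle\ge0,
$$
where $E_0$ is the ground state energy. At fixed $T$ we have $M\to\infty$ as $\nu\to0$.

### 3.1 Upper and lower bounds

**Lemma 3.1.** *For small $\nu$, a square $G$ of side comparable to $T^{1/2}\xi$ supports a state, vanishing near $\partial G$, with energy at most $-(1-CT^{-1/2})\nu\rho|G|/2$.*

*Proof.* Let $N=\lfloor\rho|G|\rfloor=O(\log\xi)$, and truncate the orbitals in $b_y^*$ at radius $r=\log^2\xi$. Choose $f$ with $\|f\|_2=1$ that is smooth on scale $\xi$, vanishes within $\xi$ of $\partial G$, and is constant at distance greater than $2\xi$ from it. Choose a smoothed logarithmic profile $J$ that vanishes for $|y|\le10r$, equals $1$ for $|y|\ge\xi/\log^5\xi$, and satisfies
$$
\sum|\nabla J|^2=\frac{2\pi+o(1)}{\log\xi},\qquad \sum|\nabla^2J|^2\le Cr^{-2}.
$$
The trial vector is
$$
\sum_{y_1,\dots,y_N}\Phi(y)\,b^*_{y_1}\cdots b^*_{y_N}|0\rangle,\qquad \Phi(y)=\prod_if(y_i)\prod_{i<j}J(y_i-y_j).
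$$
The centers are separated, so each nonzero matrix element of $1$ or $K$ matches the pairs in a unique way. The Rayleigh quotient thus equals that of $N$ distinguishable pairs. The truncation can then be removed with an error smaller than any power of $\xi^{-1}$.

By (2.2) the squared norm is $1-o(1)$, and the expectation of $K$ is at most
$$
\sum_i\big(\mathsf t\|\nabla_i\Phi\|^2+C\|\nabla_i^2\Phi\|^2\big)
\le\mathsf tN\|\nabla f\|_2^2+\frac{2\pi\mathsf t}{\log\xi}N^2\|f\|_4^4+o(\nu N).
$$
Indeed, cross terms and three-body terms carry a factor $\log^{-5}\xi$ from the range of $J$, and second differences of $J$ carry a factor $r^{-2}$. Subtract $\nu N$ and use (2.1). ∎

For a weight $w$ put $K_w=\sum_yw_y\langle h_y\rangle$, $N_w=\frac12\sum_yw_y\langle n_y\rangle$ and $W=\sum_yw_y$.

**Lemma 3.2.** *Suppose that $|\log w_y-\log w_z|\le|y-z|/\xi$, and that $\lambda_y\in[0,2]$ is constant on cells. Then every state satisfies*
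$$
K_w\ge\frac\nu2\sum_yw_y\big(\lambda_y\langle n_y\rangle-\lambda_y^2\rho\big)-o(1)\,(K_w+\nu N_w+\nu\rho W).
$$

*Proof.* Fix $\epsilon$, and take $\zeta,r$ from Lemma 2.3. Tile $\Gamma$ by dyadic squares $G$ with $M_0=\rho|G|\in[1/\epsilon,4/\epsilon]$. Divide each $G$ into $P^2$ squares of side $R$, where $P$ will be large. The *core* of such a square consists of its sites at distance at least $\epsilon R$ from its boundary.

For an occupation configuration $X$, let $\mathfrak m(X)$ count the cores in $G$ that contain an up electron. Let $f_X(y)$ be the amplitude of $X$ in $\tilde b_y\psi$, and put
$$
\mathcal E_X=\sum_{y\in G}\big(|\nabla f_X(y)|^2+1_{\operatorname{dist}(y,X)\le r+1}|f_X(y)|^2\big).
$$
Lemma 2.2 gives $\sum_X\mathcal E_X\le C_\epsilon\bar h(G)$, where $\bar h(G)=\sum_{y\in G}\bar h_y$.

The function $f'=(|f_X|-\mathcal E_X^{1/2})_+$ vanishes near every electron of $X$ in $G$. A function that vanishes at the center of a disc of radius $R'$ has squared mean at most $(\log R'+C)/2\pi$ times its Dirichlet energy in the disc. Apply this to one disc of radius $\epsilon R$ for each occupied core. By the Poincaré inequality, the mean of $f'$ on the disc differs from the root mean square of $f_X$ on $G$ by at most $C_{\epsilon,P}\mathcal E_X^{1/2}$. Lemma 2.3 and (2.1) now give
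$$
\sum_{y\in G}(\zeta*\langle h\rangle)_y+C\epsilon\bar h(G)\ge(1-\epsilon)\frac\nu{2M_0}\sum_{y\in G}\|\mathfrak m^{1/2}\tilde b_y\psi\|^2 .
$$
The operator $\mathfrak m$ commutes with down-spin operators. By Lemma 2.2(iii) we may therefore replace $\tilde b_y$ by $c_{y\uparrow}$, losing another factor $1-\epsilon$ and a term $o(1)\bar h(G)$. The new sum is at least
$$
\langle\mathfrak m(\mathfrak m-1)\rangle\ge(2\lambda M_0-1)\langle\mathfrak m\rangle-\lambda^2M_0^2 .
$$

It remains to compare $\mathfrak m$ with the number of up electrons. In a small square containing an electron of $X$, the disc estimate and the Poincaré inequality give $\sum|f_X|^2\le C_\epsilon R^2\log R$ times the contribution of that square to $\mathcal E_X$. By Lemma 2.2(iii), the expected number of up electrons that share their square with another one is therefore at most
$$
C_\epsilon R^2\log R\ \bar h(G)\le C_\epsilon P^{-2}\bar h(G)/\nu .
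$$
Choose $P$ so that this is at most $\epsilon\bar h(G)/\nu$. By the Poincaré inequality and Lemma 2.2, the up electrons outside the cores are a fraction at most $C\epsilon$ of all up electrons in $G$, up to $C_\epsilon|G|\bar h(G)=o(1)\bar h(G)/\nu$. The same lemma compares the numbers of up and down electrons.

Sum over $G$ with the weight $w$, which is constant on each $G$ up to a factor $1+o(1)$. Then let $\epsilon\to0$. ∎

### 3.2 Localization

**Lemma 3.3.** *Let $w_y=\exp(-\operatorname{dist}(y,\Omega)/T\xi)$. For small $\nu$, every state satisfies*
$$
K_w-\nu N_w\le\nu MI-\tfrac12\nu\rho W+CT^{-1/2}(\nu\rho W+K_w+\nu N_w).
$$

*Proof.* Write $d_y=\operatorname{dist}(y,\Omega)$ and $\Omega_j=\{d\le j\}$. We first remove the pairs from a layer around $\partial\Omega_j$.

Attach to each site an empty qubit with lowering operator $q_y$. Choose $\theta_y\in[0,\pi/2]$ with Lipschitz constant $C/\xi$, equal to $\pi/2$ when $|d_y-j|\le\xi$ and to $0$ when $|d_y-j|\ge2\xi$. Evolve for $0\le\tau\le1$ by the unitary $e^{\tau\mathcal G}$, where
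$$
\mathcal G=\sum_y\theta_y(q_y^*b_y-b_y^*q_y).
$$
In this proof we define control with respect to
$$
\hat h_y=h_y+\sum_i(\nabla_iq_y)^*\nabla_iq_y+q_y^*q_yn_y+\nu(n_y+q_y^*q_y).
$$
The operators $\theta_zq_z-\theta_yq_y$, $\ q_yq_z=q_y(q_z-q_y)$ and $q_yc_{z\sigma}$ are then controlled, with constants polynomial in $|y-z|$.

Each operator whose square occurs in $\hat h_y$ has a controlled commutator with $\mathcal G$, as we now check.

- For $A_{y,s}$, use $\sum_z[A_{y,s},b_z^*]=0$ to replace $\theta_zq_z$ by $\theta_zq_z-\theta_yq_y$. Apply Lemma 2.2(ii) to $[A_{y,s},b_z]$.
- The commutator of $C^\sigma_{y,s}$ consists of terms $c^*cq$.
- Modulo controlled operators,
$$
[q_y,\mathcal G]=\theta_yb_y,\qquad [b_y,\mathcal G]=-\theta_yq_y .\tag{3.1}
$$
This handles $\nabla q_y$ and $\sqrt\nu\,q_y$.
- The commutator $[c_{y\sigma},\mathcal G]$ consists of terms $c^*q$. This handles $\sqrt\nu\,c_{y\sigma}$, and together with Lemma 2.2(i) it handles $q_yc_{y\sigma}$.

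All these commutators also decay exponentially away from the support of $\theta$.

Put $v_y=e^{-|d_y-j|/\xi}$ and $\mathcal R=K_v+\nu N_v$, evaluated in the initial state. Grönwall's inequality gives $\sum_yv_y\langle\hat h_y\rangle_\tau\le C\mathcal R$. It follows that $\sum_{y\notin\Omega_j}\langle h_y-\nu n_y/2\rangle_\tau$ changes by at most $C\mathcal R$. Where $\theta_y=\pi/2$, (3.1) rotates $b_y$ into the initially empty $q_y$. Together with Lemma 2.2 this yields
$$
\sum_{|d_y-j|\le\xi}\langle n_y\rangle_{\tau=1}\le C\mathcal R .
$$

Now discard the qubits and replace the state inside $\Omega_j$ by the vacuum. By quasi-locality, the resulting energy exceeds $\sum_{y\notin\Omega_j}\langle h_y-\nu n_y/2\rangle_{\tau=1}$ by at most
$$
C\sum_ye^{-c|d_y-j|}\langle n_y\rangle_{\tau=1}\le C\mathcal R .
$$
Fill the squares of a fixed grid that lie inside $\Omega_j$ with the states of Lemma 3.1. The total energy is at least $E_0$.

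Finally, average this inequality over $j\ge0$ with $\mathbb P(j\ge n)=e^{-n/T\xi}$. The mean of $1_{\Omega_j}$ is $w$, the mean of $v$ is at most $Cw/T$, and the mean filled area is at least $(1-CT^{-1/2})W$. ∎

### 3.3 Cell spins

From now on $x$ denotes a cell, and distances are measured in cells. Fix a probability weight $f_x$ on the cell $x$, obtained by translating a single weight, with $f_x\le C\ell^{-2}$ and $|\nabla f_x|\le C\ell^{-3}$. Define the *cell spin* $S_x$ and the operator $Y$ by
$$
S_x=\rho^{-1/2}\sum_yf_x(y)b_y,\qquad Y=Y(\lambda)=\sum_x\bar\lambda_xS_x .
$$
Let $\lambda^*_x$ be the maximum of $|\lambda|$ on the box containing $x$. Put $\|\lambda\|_*=\sum_x\lambda_x^*$ and $\hbar=CT^2/M$, with $C$ sufficiently large.

**Proposition 3.4.** *For large $T$ and small $\nu$, every state and every $\Omega$ satisfy*
$$
K_w+\nu N_w\le C\nu M(|\Omega|+I),\tag{3.2}
$$
$$
\sum_{x\in\Omega}|\langle S_x^*S_x\rangle-1|\le C\delta|\Omega|+CI/\delta\qquad(T^{-1/4}\le\delta\le1),\tag{3.3}
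$$
$$
\sum_{x\in\Omega}\|(S_x-S_{x+z})\psi\|^2\le Cr^2T^{-2}(|\Omega|+I).\tag{3.4}
$$
*In (3.4), $|z|\le r\le T^2$, and $z$ may depend on the box. If $\hbar\|\lambda\|_\infty^2\le c$, then also*
$$
\big|\operatorname{Re}\langle e^Y\hat He^{-Y}\rangle-I\big|\le\tfrac12I+\hbar\sum_x\lambda_x^{*2}.\tag{3.5}
$$

*Proof.* Combine Lemmas 3.2 and 3.3, noting that $W\le C\ell^2|\Omega|$. The choice $\lambda=2$ gives (3.2). Next choose $\lambda=1\pm\delta$ on the cells of $\Omega$, with suitable signs, and $\lambda=1$ elsewhere. This gives (3.3) with $\langle S_x^*S_x\rangle$ replaced by the cell average of $\langle n_y\rangle/2\rho$. Lemma 2.2, (3.2) and the Poincaré inequality, with $\nu\ell^2\le T^{-2}$, give the stated form of (3.3). They also give (3.4).

For (3.5), note that $e^YHe^{-Y}=H+[Y,H]+\frac12[Y,[Y,H]]$. Write $Y=\sum_y\bar u_yb_y$, and normal order the double commutators of $H$ with $Y$ and $Y^*$.

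- In the mixed ones, the constant term is at most $C\sum(|\nabla u|^2+\nu|u|^2)$ by (2.2). The other terms are bounded by $|u|^2$ times the local density.
- In $[Y,[Y,H]]$ every monomial has four annihilators. The local expectations are at most $C\bar h^{1/2}\le C(\rho+\bar h/\rho)$.

Apply (3.2) to the level sets of $\lambda^*$. It follows that all double commutators of $\hat H$ have expectation at most
$$
CT^2M^{-1}\Big(\sum_x\lambda_x^{*2}+\|\lambda\|_\infty^2I\Big).
$$
Put $P=Y-Y^*$ and $\phi(\tau)=\langle e^{\tau P}\hat He^{-\tau P}\rangle\ge0$. The bound just obtained gives $|\phi''|\le\eta\phi+d$, where $\eta$ is small and $d=CT^2M^{-1}\sum\lambda^{*2}$. Taylor's formula on $[-8,8]$ then gives $|\phi'(0)|\le\phi(0)/4+Cd$. Since $\phi'(0)=2\operatorname{Re}\langle[Y,\hat H]\rangle$, (3.5) follows. ∎

## 4 Estimation of the generating function

Define
$$
F_\Theta(\lambda)=\log\big\|e^{Y(\lambda)}e^{-\Theta\hat H}\big\|+\hbar\sum_x|\lambda_x|^2,\qquad
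(\lambda,m)=\operatorname{Re}\sum_x\bar\lambda_xm_x .
$$
We often omit $\Theta$. After $T$ we choose a large $\Theta_1$, and then a small $\nu$. All fields below satisfy $\|\lambda\|_\infty\le\Theta_1$, so (3.5) applies. The function $F$ is invariant under translations, global phase rotations and complex conjugation. It is nonincreasing in $\Theta$, and $F(0)=0$.

### 4.1 Comparison with the energy

**Lemma 4.1.** *The function $F_\Theta$ is convex and nonnegative. Moreover,*
$$
F_\Theta(\lambda)\le\sup_\psi\big(\operatorname{Re}\langle Y\rangle-\tfrac12\Theta I\big)+(\Theta+1)\hbar\sum_x\lambda_x^{*2},\tag{4.1}
$$
$$
\operatorname{Re}\langle Y\rangle\le F_\Theta(\lambda)+\Theta I\quad\text{in every state.}\tag{4.2}
$$

*Proof.* The $S_x$ commute with each other. In a direction $Y'=Y(\lambda')$, the Hessian of $\log\|e^Y\chi\|$ equals $\frac12(\operatorname{Var}(Y'+Y'^*)-\langle[Y',Y'^*]\rangle)$, evaluated in the normalized vector $e^Y\chi$. Since $\|[Y',Y'^*]\|\le C\sum|\lambda'_x|^2/M$, the function $F$ is a supremum of convex functions. It is even, so it is nonnegative.

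For (4.1), differentiate $\log\|e^{\tau Y/\Theta}e^{-\tau\hat H}\chi\|$ on $0\le\tau\le\Theta$ and use (3.5).

For (4.2) put $X=(Y+Y^*)/2$. The generator of $\tau\mapsto e^{\tau Y}e^{(1-\tau)X}\chi$ is anti-Hermitian, up to multiples of $[Y,Y^*]$ and $[Y,[Y,Y^*]]$. Hence $\|e^X\chi\|\le e^{\hbar\sum|\lambda|^2}\|e^Y\chi\|$. This gives $e^{2X}\le e^{2F+2\Theta\hat H}$, and (4.2) follows from operator monotonicity of the logarithm. ∎

**Lemma 4.2.** *(i) If $\Theta\ge\Theta_1/2$ and $\|\lambda\|_\infty\le c\Theta_1$, then*
$$
F(\lambda)\le\sum_x|\lambda_x|+C\big(T^{-1/4}+\|\lambda\|_\infty/\Theta_1\big)\|\lambda\|_* .
$$

*(ii) Let $\Theta\ge\Theta_1$, $T\le a\le c\Theta_1$ and $\delta=T^{-1/4}+(a/\Theta_1)^{1/2}$. Suppose $\|\lambda\|_\infty\le a$ and $\|\lambda\|_*\le a|\Omega|$. Then there are a function $m$ on all cells and a number $\mathcal I$, with $0\le\mathcal I\le C\|\lambda\|_*+CT^{1/2}|\Omega|$, such that*
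$$
F(\eta)\ge(\eta,m)-\mathcal I\quad\text{for all }\eta,\tag{4.3}
$$
$$
F(\lambda)\le(\lambda,m)-\mathcal I+CT^{1/2}|\Omega|,\qquad \sum_{x\in\Omega}\big||m_x|-1\big|\le C\delta|\Omega|.\tag{4.4}
$$

*(iii) Let $\lambda=0$, and let $\psi_0$ be any ground state. In (ii) one may take $m_x=\langle S_x\rangle+2\hbar\lambda'_x$, with the expectation in $\psi=e^{Y(\lambda')}\psi_0/\|e^{Y(\lambda')}\psi_0\|$. Here $\lambda'$ is supported in $\Omega$, $\|\lambda'\|_\infty\le T^{1/2}$ and $I\le|\Omega|$.*

*Proof.* For (i), use (4.1) at time $\Theta_1/2$, and apply (3.3) to the level sets of $\lambda^*$.

For (ii), maximize $F(\lambda+\lambda')-T^{-1/4}\sum|\lambda'_x|^2$ over fields $\lambda'$ supported in $\Omega$ with $|\lambda'_x|\le T^{1/2}$. Put $Y=Y(\lambda+\lambda')$. Let $\chi$ be a unit vector attaining the norm of $e^Ye^{-\Theta\hat H}$, and let $\psi$ be its normalized image. The function
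$$
f(\eta)=\log\|e^{Y(\eta)}e^{-\Theta\hat H}\chi\|+\hbar\sum|\eta_x|^2
$$
is smooth and convex. It lies below $F$ and touches it at $\lambda+\lambda'$. Its gradient there is $m=\langle S\rangle+2\hbar(\lambda+\lambda')$. So (4.3) holds with $\mathcal I=(\lambda+\lambda',m)-f(\lambda+\lambda')$, and $\eta=0$ shows that $\mathcal I\ge0$.

The vectors $\chi,\psi$ are right and left singular vectors. Therefore $\langle\psi,e^Y\hat He^{-Y}\psi\rangle=\langle\chi,\hat H\chi\rangle$, and Jensen's inequality gives
$$
\tfrac12\Theta\langle\chi,\hat H\chi\rangle\le\log\|e^{\Theta\hat H/2}\chi\|\le(F_{\Theta/2}-F_\Theta)(\lambda+\lambda')\le Ca|\Omega| .
$$
By (3.5), $I\le C\delta^2|\Omega|$. Hence (3.3) gives $\sum_{x\in\Omega}|\langle S_x^*S_x\rangle-1|\le C\delta|\Omega|$.

At a coordinate with $|\lambda'_x|<T^{1/2}$, the second derivative test gives $\langle S_x^*S_x\rangle-|\langle S_x\rangle|^2\le2T^{-1/4}$. At any other coordinate of $\Omega$, the first derivative test gives $|m_x|\ge1$. This proves the second inequality in (4.4). The first follows from $F(\lambda)\le f(\lambda+\lambda')$. Taking $\eta=2\lambda$ in (4.3) then gives the upper bound on $\mathcal I$.

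For (iii), fix $\chi=\psi_0$ from the start and maximize $f(\lambda')-T^{-1/4}\sum|\lambda'_x|^2$. In this case $\langle\chi,\hat H\chi\rangle=0$, and the same proof applies. ∎

### 4.2 The Lee–Yang property

A *spin* is a convex combination of cell spins. For a finite family of spins $(S_\alpha)_{\alpha\in J}$, with repetitions allowed, we regard $F$ as a function of $\lambda\in\mathbb C^J$ through $Y=\sum\bar\lambda_\alpha S_\alpha$. We write $m_\alpha$ for the corresponding convex combination of the $m_x$, and $a\mathbf 1$ for the constant field on $J$.

**Lemma 4.3.** *We have $F(\lambda)\le F(|\lambda|)$. On $\{\operatorname{Re}\lambda_\alpha>0\}$, $F(\lambda)=\mathcal F(\lambda,\bar\lambda)$, where $\mathcal F$ is holomorphic on the product of right half-planes. Its real part is at most $F(a\mathbf1)$ when all its arguments have modulus at most $a$. For real $u$,*
$$
\mathcal L(u):=-\frac{d^2}{d\tau^2}F(ae^{i\tau u})\Big|_{\tau=0}=\frac12\sum_{\alpha,\beta}c_{\alpha\beta}(u_\alpha-u_\beta)^2,\qquad c_{\alpha\beta}=c_{\beta\alpha}\ge0 .
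$$
*Let $\theta_\alpha$ be arbitrary angles and $\mathcal V\ge F(2a\mathbf1)$. Suppose that $F(ae^{i\theta})\ge F(a\mathbf1)-E\mathcal V$. Then every function $u:\mathbb R/2\pi\mathbb Z\to[-1,1]$ with Lipschitz constant at most $1/t$, where $t\le1$, satisfies*
$$
\mathcal L(u\circ\theta)\le C\mathcal V\,\big(E/t^2+\sqrt E\,\big).\tag{4.5}
$$

*Proof.* Consider the trace of a product of free propagators and factors $1+z_ic^*_\uparrow(f_i)c^*_\downarrow(f_i)$ and $1+w_jc_\downarrow(f'_j)c_\uparrow(f'_j)$, with real $f_i,f'_j$. Separate the two spin species and apply Wick's rule. The signs cancel, and the trace is a positive multiple of
$$
\sum_{|A|=|A'|}\det(G_{A',A})^2\,z^Aw^{A'}=\det(1+zG^{\mathsf T}wG),
$$
where $G$ is the real contraction matrix. This does not vanish if all $\operatorname{Re}z_i,\operatorname{Re}w_j>0$, since $z^{-1}+G^{\mathsf T}wG$ then has positive definite real part.

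An interaction factor $1+\gamma\Delta_y^*\Delta_y$, $\gamma>0$, arises from $(1+z\Delta_y^*)(1+w\Delta_y)$ by applying $1+\gamma\partial_z\partial_w$ at $z=w=0$. By the Lieb–Sokal lemma [LS, Proposition 2.2], this operation preserves nonvanishing on right half-planes unless the result is identically zero. Here the constant term is positive.

By the product formula, the function
$$
Z_n(\lambda,\lambda')=e^{2n\hbar\sum_x\lambda_x\lambda'_x}\operatorname{Tr}\Big(e^{-2\Theta\hat H}e^{\sum\lambda_\alpha S_\alpha^*}e^{\sum\lambda'_\alpha S_\alpha}\Big)^n
$$
is thus a locally uniform limit of specializations of multi-affine polynomials $P(z,w)$. In the scalar factor, $\lambda_x,\lambda'_x$ are the induced cell fields, and this factor is approximated by products of terms $1+\gamma zw$ in new variables. The polynomials $P$ have nonnegative coefficients and no zeros on right half-planes. Each of their monomials has equal degree in $z$ and $w$.

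Now $(2n)^{-1}\log Z_n(\lambda,\bar\lambda)\to F(\lambda)$ as $n\to\infty$. The first assertions follow from positivity of the coefficients and Montel's theorem.

The polynomial $\prod_jw_j\cdot P(z,1/w)$ is homogeneous and has no zeros on right half-planes. Apply Lemma A.1 to it, with the variables rescaled by the field $a\mathbf 1$, and pass to the limit. We obtain $c_{\alpha\beta}\ge0$ and, for $0<\kappa\le ct^2$,
$$
F(ae^{i\theta})-F(a\mathbf1)\le-\kappa\mathcal L(u\circ\theta)+\tfrac12\big(F(e^{C\kappa^2}a\mathbf1)-F(a\mathbf1)\big).
$$
The function $s\mapsto F(e^sa\mathbf1)$ is convex, so the last term is at most $C\kappa^2\mathcal V$. The choice $\kappa=c\min(t^2,\mathcal L(u\circ\theta)/\mathcal V)$ gives (4.5). ∎

Let $\mathcal L(u,v)$ denote the associated bilinear form. Let $p_\alpha=\partial F/\partial\operatorname{Re}\lambda_\alpha$ at $a\mathbf1$.

**Lemma 4.4.** *Let $\tau$ be small, and let $v$ be real with $|v|\le1$. Suppose that*

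- *$F(\lambda)\le\sum|\lambda_\alpha|+\tau a|J|$ whenever $|\lambda_\alpha|\le4a$;*
- *$F(a\mathbf1)\ge(1-\tau)a|J|$;*
- *$F(iav)\le\tau a|J|$.*

*Then $\sum|p_\alpha-1|\le2\tau|J|$ and $\sum_\beta c_{\alpha\beta}\le ap_\alpha$, where $c_{\alpha\alpha}=0$. For real $u$ with $|u|\le1$,*
$$
\Big|\mathcal L(u,v)-a\sum u_\alpha v_\alpha\Big|\le C\tau^{1/6}a|J| .
$$
*In particular, if $\sum u_\alpha v_\alpha\ge c|J|$ and $\tau$ is small enough, then $\mathcal L(u)\ge c'a|J|$.*

*Proof.* For any signs $\sigma_\alpha$, convexity gives
$$
a\sum\sigma_\alpha p_\alpha\le F(a(1+\sigma))-F(a\mathbf1)\le a\sum\sigma_\alpha+2\tau a|J| .
$$
This is the first bound.

Next, $\mathcal L(u)=a\sum p_\alpha u_\alpha^2-\chi(u)$, where $\chi(u)\ge0$ is the Hessian of $F$ in the direction $iau$. This gives the second bound, and also $\chi(u)\le Ca|J|$.

Consider $f(z)=\mathcal F(a+izav,\,a-izav)-F(a\mathbf1)$. It is even and holomorphic for $|z|<1$, and its real part is at most $Ca|J|$. By the Borel–Carathéodory inequality, $|f|\le Ca|J|$ for $|z|\le1/2$. For real $|z|\le1/2$, convexity gives
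$$
f(z)\le\tfrac12F(2a\mathbf1)+\tfrac12F(2izav)-F(a\mathbf1)\le2\tau a|J| .
$$
Taylor's formula at $z=\tau^{1/3}$ gives $\chi(v)=f''(0)\le C\tau^{1/3}a|J|$. The remaining claims follow from the Cauchy–Schwarz inequality, applied first to $\chi$ and then to $\mathcal L$. ∎

## 5 Proof of the theorem

### 5.1 Improving a bound on phase differences

Let $(Z_i)$ be a family of differences of two spins. We say that it satisfies $\mathsf C(a,t)$ if, for every subfamily $J$ and all $|\lambda_i|\le a$,
$$
F\le ta|J|\qquad\text{at }Y=\sum_{i\in J}\bar\lambda_iZ_i .
$$
Together with (4.3), this property gives
$$
\sum_{i\in J}|m(Z_i)|\le t|J|+\mathcal I/a,\tag{5.1}
$$
where $m(S_\alpha-S_\beta)=m_\alpha-m_\beta$. Convexity of $F$ gives the following rules.

- The property persists when $a$ is decreased, and under averages of families.
- The termwise sum of $R$ families satisfying $\mathsf C(a,t)$ satisfies $\mathsf C(a/R,Rt)$.
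- If each member is repeated at most $n$ times, the new family satisfies $\mathsf C(a/n,t)$.

We say that a family of spins satisfies $\mathsf A(a,\delta)$ if two conditions hold for every subfamily $J$, in which each spin may appear twice. First, $F(\lambda)\le\sum|\lambda_\alpha|+\delta a|J|$ whenever $|\lambda_\alpha|\le4a$. Second, whenever $|\lambda_\alpha|\le a$, there are $m$ and $\mathcal I\ge0$ satisfying (4.3) and
$$
F(\lambda)\le(\lambda,m)-\mathcal I+\delta a|J|,\qquad \sum_{\alpha\in J}\big||m_\alpha|-1\big|\le\delta|J| .
$$
Take $\lambda=0$ here and use $F(a\mathbf1)\ge F(ae^{i\arg m})$. This gives
$$
F(a\mathbf1)\ge(1-2\delta)a|J| .\tag{5.2}
$$

We also use an elementary fact. For $0<t\le2$, choose $u$ uniformly among $\cos n\theta$ and $\sin n\theta$ with $1\le n\le C/t$. Then
$$
\mathbb E\,(u(\theta)-u(\theta'))^2\ge c\qquad\text{whenever }|e^{i\theta}-e^{i\theta'}|>t .\tag{5.3}
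$$

**Lemma 5.1.** *There are $\tau_0,c_1>0$ with the following property. Let $t\le\tau_0$. Suppose that the differences $Z_i=S_i-S_i'$ satisfy $\mathsf C(a,\tau_0)$, and that their endpoints satisfy $\mathsf A(a,c_1t^2)$. Then the differences satisfy $\mathsf C(c_1ta,t)$.*

*Proof.* Put $\delta=c_1t^2$. Fix $J$ and coefficients $|\lambda_i|\le c_1ta$, and take the corresponding $m,\mathcal I$. Let $\theta=\arg m$ and $d_i=|e^{i\theta_i}-e^{i\theta_i'}|$.

For $\eta>0$ put $J_\eta=\{i\in J:d_i>\eta\}$. We work with the $2|J_\eta|$ endpoints of these pairs. By (5.3) there is a function $u$, with Lipschitz constant $C/\eta$, such that
$$
\sum_{J_\eta}|u(\theta_i)-u(\theta_i')|\ge c|J_\eta| .
$$
Let $v$ take the values $\pm1$ on the two endpoints of each pair, with signs matching these differences. For small $\tau_0$, Lemma 4.4 gives $\mathcal L(u\circ\theta)\ge ca|J_\eta|$.

On the other hand, (4.3) and $\mathsf A$ give
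$$
F(ae^{i\theta})\ge F(a\mathbf1)-C(\delta a|J|+\mathcal I).
$$
By (4.5), with $\mathcal V=Ca|J_\eta|$,
$$
|J_\eta|\le C(\delta|J|+\mathcal I/a)/\eta^2 .\tag{5.4}
$$
Integration over $\eta\ge t/4$ gives $\sum d_i\le t|J|/4+C(\delta|J|+\mathcal I/a)/t$. Hence
$$
F(\lambda)\le c_1ta\Big(\sum d_i+2\delta|J|\Big)-\mathcal I+2\delta a|J|\le\tfrac14c_1t^2a|J|+C\delta a|J|,
$$
provided that $c_1$ is small. To absorb the last term, we first fix the constant multiplying $ta$ and then take the constant in $\delta$ smaller. Calling the smaller constant $c_1$ proves the claim, since $\mathsf C$ persists when $a$ is decreased. ∎

### 5.2 Order inside a box

The inequalities of Section 3 are averages over boxes, so they do not exclude thin walls across which the phase jumps. We remove such walls by translating the test field. In this subsection $\Theta=\Theta_1$.

Say that $\overline{\mathsf C}(r;a,t)$ holds if
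$$
F\le ta|\Omega|\qquad\text{at }Y=\sum_{x\in\Omega}\bar\lambda_x(S_x-S_{x+z}),
$$
for every $\Omega$, all $|\lambda_x|\le a$, and all displacements $|z|\le r$, which may depend on the box. Split a displacement into $R$ pieces, and sort the intermediate cells among the nine adjacent boxes. For $Rr\le T^2$ this gives
$$
\overline{\mathsf C}(r;a,t)\ \Longrightarrow\ \overline{\mathsf C}(Rr;a/9R,9Rt).\tag{5.5}
$$

**Lemma 5.2.** *After decreasing $\tau_0$ and $c_1$, the following holds. Let $a,\delta$ be as in Lemma 4.2(ii), and let $t\le\tau_0$. Suppose that*
$$
r\le D\le cT^2,\qquad \Theta_1T^2\le caD^2,\qquad t\ge C\big(\sqrt\delta+(D/T^2)^2\big).
$$
*Then $\overline{\mathsf C}(r;a,\tau_0)$ implies $\overline{\mathsf C}(r;c_1ta,t)$.*

*Proof.* *Step 1: the jumps of $\mathcal L$ are short.* Let $\Omega'$ be any union of boxes, and let $J$ consist of the cells within one box of it. Consider $\mathcal L$ for the field $a\mathbf1$ on $J$. By Lemma 4.2, the first two hypotheses of Lemma 4.4 hold with $\tau=C\delta$.

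By (4.1) and (3.3), there is a state with
$$
\sum_J\operatorname{Re}\langle S_x\rangle\ge(1-C\delta)|J|,\qquad \Theta_1I\le C\delta a|J| .
$$
For $|k|\le1/D$, let $u$ be $\cos(k\cdot x)$ or $\sin(k\cdot x)$ on $J$. Extend it to the lattice sites, and cut it off over one further box. Apply the gauge transformation that rotates pairs by the angle $\pm u$.

For one of the two signs, (3.2) shows that $I$ increases by at most $CT^2D^{-2}|J|$. The cell expectations are rotated by $e^{\pm iu_x}$, up to a total error $C|J|/D$. By (4.2),
$$
F(ae^{iu})\ge F(a\mathbf1)-Ca|J|\big(\delta+D^{-1}+\Theta_1T^2/aD^2\big).
$$
Use (4.5) and average over $k$. We find that $\sum_{|x-x'|>D}c_{xx'}\le c_*a|\Omega'|$, where $c_*$ can be made any prescribed small constant by the choice of constants in the hypotheses.

*Step 2: the jumps spread in all directions.* For a box $Q\subset\Omega'$ define
$$
\kappa_Q(z)=\frac{1_{|z|\le D}}{a|Q|}\sum_{x\in Q}c_{x,x+z},\qquad
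\mathsf g_Q(k)=\sum_z\kappa_Q(z)\,|1-e^{ik\cdot z}|^2 .
$$
By Lemma 4.4, $\kappa_Q$ has total mass at most $2$ for at least three quarters of the boxes. We claim that, for at least three quarters of the boxes,
$$
\mathsf g_Q(k)\ge c\quad\text{for all }k\in[-\pi,\pi]^2\text{ with }|k|\ge C/r .
$$

Suppose not, and choose a violating momentum $k_Q$ in each bad box. Put $u_x=e^{ik_Q\cdot x}$ on the bad boxes and $u=0$ elsewhere. Choose $|z_Q|\le r$ with $\cos(k_Q\cdot z_Q)\le1/2$. Apply Lemma 4.4 to the real and imaginary parts of $u$ and of
$$
v=\tfrac1{10}\sum_xu_x(\delta_x-\delta_{x+z_Q}).
$$
The hypothesis $\overline{\mathsf C}$ supplies the bound on $F(iav)$. Since $\operatorname{Re}\sum\bar uv\ge c|\Omega'|$, we obtain
$$
\mathcal L(\operatorname{Re}u)+\mathcal L(\operatorname{Im}u)\ge c'a|\Omega'| .
$$
However, the left side is at most
$$
a\sum_{Q\text{ bad}}|Q|\,\mathsf g_Q(k_Q)+Ca|\Omega'|\,(c_*+D/T^2+\delta).
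$$
The last term accounts for long jumps and for cells near box boundaries. For small constants this is a contradiction.

Call a box *good* if it has both properties. At least half of the boxes are good. For these, $\mathsf g_Q(nk)\le n^2\mathsf g_Q(k)$ gives $|1-e^{ik\cdot z}|^2\le C\mathsf g_Q(k)$ for all $k$ and all $|z|\le r$. Let $3Q$ be the union of $Q$ and its neighbors. Plancherel's formula with a Lipschitz cutoff yields, for $|u|\le1$ and $|z|\le r$,
$$
\sum_{x\in Q}(u_x-u_{x+z})^2\le C\sum_{z'}\kappa_Q(z')\sum_{x\in3Q}(u_x-u_{x+z'})^2+C(D/T^2)^2|Q| .\tag{5.6}
$$

*Step 3: translating the test.* Fix $\Omega$, the displacements, and coefficients $|\lambda_x|\le c_1ta$. Apply Lemma 4.2(ii) on the union of all boxes within three boxes of $\Omega$, and put $\theta=\arg m$. For $\eta\ge t/4$, let $\Omega'$ consist of the boxes of $\Omega$ on which the mean of $|e^{i\theta_x}-e^{i\theta_{x+z}}|$ exceeds $\eta$. Set
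$$
E=(\delta|\Omega|+\mathcal I/a)/|\Omega'| .
$$
By translation invariance, (4.3) and (4.4), every shift $|x_0|\le2T^2$ satisfies
$$
F\big(ae^{i\theta(\cdot+x_0)}1_J\big)\ge F(a1_J)-CEa|\Omega'| .
$$
The form $\mathcal L$ does not depend on $x_0$. Apply (4.5) and average over $x_0$. The averaged form dominates the first term on the right of (5.6), summed over $Q$ and multiplied by $ca$.

By (5.3), the fraction of cells in good boxes with $|e^{i\theta_x}-e^{i\theta_{x+z}}|>t'$ is thus at most
$$
C\big(E/t'^2+\sqrt E+(D/T^2)^2\big).
$$
Integration over $t'\ge\sqrt E$ gives $\eta\le C\sqrt E+C(D/T^2)^2$, and hence $E\ge c\eta^2$. This is the analogue of (5.4), and we conclude as in Lemma 5.1. ∎

**Proposition 5.3.** *For every $\delta_1>0$ and all sufficiently large $T$, there is $c_T\in(0,T^{-1/2}]$ such that $\overline{\mathsf C}(T^2;c_T\Theta_1,\delta_1)$ holds for large $\Theta_1$ and small $\nu$.*

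*Proof.* Let $R$ be a large integer and $\tau=\tau_0/9R$. By (3.4) and (4.1), the property $\overline{\mathsf C}(r;a,\tau)$ holds for some $r\asymp_RT$ and some $a\asymp_R\Theta_1$. We may take $a/\Theta_1$ as small as we like, depending on $R$.

Apply (5.5), and then Lemma 5.2 with $t=\tau$. This multiplies $r$ by $R$ and $a$ by $c/R^2$. We choose $R$ so that the last factor exceeds $R^{-2-1/32}$. At range $r$ we may then take
$$
a\asymp_R\Theta_1(T/r)^{2+1/32},\qquad D=C_R\,rT^{1/64}.
$$
For large $T$, the iteration continues up to $r\asymp_RT^{2-1/16}$.

At this range $\delta\le2T^{-1/4}$ and $(D/T^2)^2\le C_RT^{-3/32}$. One more application of Lemma 5.2 gives the threshold $t=C_RT^{-3/32}$. Finally, (5.5) with $O_R(T^{1/16})$ pieces gives range $T^2$ and threshold $C_RT^{-1/32}$. ∎

### 5.3 Induction over scales

Fix a power of two $R\ge16$ with $R^{-1/4}\le c_1\tau_0/2$, and put $\tau=\tau_0/2R$. Let $\tau_1$ be small compared with $\tau^2$, and let $\delta_1$ be small compared with $\tau_1^2$. Take $T$ from Proposition 5.3, with $T^{-1/4}\le\delta_1$. Put
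$$
a_0=c_T\Theta_1T^4,\qquad a_{\min}=T^5\delta_1^{-2}.
$$
Define
$$
l_1=T^2,\qquad a_1=\delta_1a_0,\qquad a_{k+1}=a_k^{5/4},\qquad l_{k+1}=r_kl_k,\qquad \alpha_k=a_kr_k^{-5/4},
$$
where $r_k$ is the largest power of $R$ not exceeding $a_k^{1/2}$. Thus $\alpha_k\asymp a_k^{3/8}$. We choose $\Theta_1$ so large that $a_1$ is as large as needed below.

A *$k$-block* is a square of side $l_k$ made of boxes, and its spin $S_B$ is the mean of its cell spins. We consider the $k$-blocks of a grid, together with one translate of that grid. All displacements $z$ are now multiples of the box side.

For every $k$ with $l_k\le L/\ell$ we prove two statements, valid for all $\Theta\ge\Theta_k$.

- **(a$_k$)** For $|z|\le l_k$, the family $(S_B-S_{B+z})$ satisfies $\mathsf C(a_k,\tau)$.
- **(b$_k$)** The spins of $k$-blocks satisfy $\mathsf A(a,c_1\tau^2)$ for $a_{\min}\le a\le a_k$.

The times $\Theta_k$ will satisfy $\Theta_ka_k/l_k^2\le\Theta_1a_1/l_1^2$. Also $a_k/l_k^2$ decreases, so Lemma 4.2(i) always gives the first condition in $\mathsf A$.

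*The first scale.* Proposition 5.3 gives (a$_1$). Let $m,\mathcal I$ come from Lemma 4.2(ii), with cell strength at most $Cc_T\Theta_1$, for a set $\Omega$ of $n$ boxes. Combine (4.3) with Proposition 5.3, average over $z$, and use (4.4). We obtain
$$
\sum_{Q\subset\Omega}\big||m_Q|-1\big|\le C(\delta_1n+\mathcal I/a_0).\tag{5.7}
$$
Hence boxes satisfy $\mathsf A(a,C\delta_1)$ for $a_{\min}\le a\le a_1$. This implies (b$_1$).

Now assume the two statements up to level $k$.

*Step 1: extending the range.* Suppose that $\mathsf C(a,\tau)$ holds for $k$-blocks at time $\Theta$, for displacements in some range. Then $\mathsf C(a/R,R\tau)$ holds in $R$ times that range. Inequalities (4.1) and (4.2) give
$$
F_{2R\Theta}(\lambda)\le RF_\Theta(\lambda/R)+CR\Theta\hbar\,a^2|J|/l_k^2 .
$$
The last term is at most $R\tau a|J|$, because $\hbar\Theta a/l_k^2$ is small. Thus $\mathsf C(a,\tau_0)$ holds at time $2R\Theta$. This use of imaginary time is what makes the argument work in two dimensions.

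Lemma 5.1 now restores the threshold and gives $\mathsf C(aR^{-5/4},\tau)$. The product $\Theta a$ has not increased. Iterating, we obtain
$$
\mathsf C(\alpha_k,\tau)\quad\text{for }k\text{-blocks and }|z|\le l_{k+1},\tag{5.8}
$$
at a time $\Theta_{k+1}\le\Theta_kr_k^{5/4}$. Average (5.8) over the $r_k^2$ sub-blocks of a $(k+1)$-block. Since $a_{k+1}\le r_k^2\alpha_k$, this gives (a$_{k+1}$). The bound on $\Theta_{k+1}a_{k+1}/l_{k+1}^2$ also follows.

*Step 2: descending to a sparse set of boxes.* We construct families $\mathcal T_j$ of $j$-blocks, for $j=k,\dots,1$. They will satisfy $\mathsf C(\beta_j,\tau)$ for every $|z|\le l_{k+1}$. Start with all $k$-blocks of the grid and $\beta_k=\alpha_k$.

Given $\mathcal T_{j+1}$, select any $n_j=\lceil4\beta_{j+1}/\alpha_j\rceil$ sub-blocks from each of its members. For a selected sub-block $B'\subset B$ write
$$
S_{B'}-S_{B'+z}=(S_{B'}-S_B)+(S_B-S_{B+z})+(S_{B+z}-S_{B'+z}).
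$$
The outer families satisfy $\mathsf C(\alpha_j/4,\tau)$, by averaging (5.8) at level $j$ over displacements. The middle family satisfies $\mathsf C(\beta_{j+1}/n_j,\tau)$. Their sum therefore satisfies $\mathsf C(\beta_{j+1}/3n_j,3\tau)$. Lemma 5.1 and (b$_j$) give $\mathsf C(\beta_j,\tau)$ with
$$
\beta_j=c_2\beta_{j+1}/n_j,\qquad c_2=c_1\tau/3 .
$$
For large $a_1$, induction gives $c_2\alpha_j/8\le\beta_j\le\alpha_j$ and $n_j\le r_j^2$, so the selection is possible.

At the level of boxes we apply Lemma 5.1 once more, using the better accuracy $C\delta_1$. We get
$$
\mathsf C(\beta,\tau_1)\quad\text{for }(S_Q-S_{Q+z})_{Q\in\mathcal T_1},\ |z|\le l_{k+1},\qquad \beta=c_1\tau_1\beta_1 .\tag{5.9}
$$
Here $\beta$ is comparable to $\alpha_1$, with constants independent of $k$ and $a_1$, and we may assume $\beta\ge a_{\min}$. Each $(k+1)$-block contains $r_k^2c_2^{k-1}\alpha_k/\beta_1$ selected boxes.

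*Step 3: recovering the modulus.* Let $J$ be a family of $(k+1)$-blocks, with a field of strength at most $a$, where $a_{\min}\le a\le a_{k+1}$. In each block take $n=\lceil a/(\tau_1\beta)\rceil$ selected boxes. There are enough of them, because for large $a_1$
$$
a_{k+1}=a_k^{5/4}\le c\,\tau_1^2c_2^k\,r_k^2\alpha_k\asymp\tau_1^2c_2^k\,a_k^{11/8}\qquad\text{for all }k .
$$
Apply Lemma 4.2(ii) on the union of these boxes. The error in (4.4) is at most $CT^{9/2}n|J|\le c_1\tau^2a|J|$, and $\mathcal I\le C\tau_1\beta n|J|$.

By (5.7), the mean of $\big||m_Q|-1\big|$ over these boxes is at most $C\tau_1$. By (5.9) and (5.1), averaged over $z$, the mean of $|m_Q-m_B|$ is at most $C\tau_1$, where $B$ is the block containing $Q$. Hence
$$
\sum_{B\in J}\big||m_B|-1\big|\le C\tau_1|J|\le c_1\tau^2|J| .
$$
This proves (b$_{k+1}$) and closes the induction. The smallness required of $\nu$ does not depend on $k$ or $L$.

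### 5.4 Completion of the proof

Choose $k$ with $l_k\le L/\ell<l_{k+1}$. Steps 1 and 2 apply at this level. They give (5.9) for any prescribed box $Q$ and all displacements on the torus.

Let $\psi_0$ be a normalized ground state, and apply Lemma 4.2(iii) with $\Omega=Q$. We obtain a unit vector
$$
\psi=e^Y\psi_0/\|e^Y\psi_0\| .
$$
Both $\|Y\|$ and $\langle\psi,(H-E_0)\psi\rangle$ are bounded independently of $L$, and $\mathcal I\le CT^{9/2}$.

By (5.7), (5.9) and (5.1), the mean of $m$ over the whole torus has modulus at least $1-C\tau_1$. Lemma 2.2(ii), (3.2) and the Poincaré inequality compare this mean with $\langle\bar\Delta\rangle$. They give
$$
|\langle\psi,\bar\Delta\psi\rangle|\ge(1-C\tau_1)\varphi_0\sqrt\rho .\tag{5.10}
$$

The annihilators $\bar\Delta$ and $Y$ commute. Therefore
$$
|\langle\psi,\bar\Delta\psi\rangle|\le\frac{\|e^Y\bar\Delta\psi_0\|}{\|e^Y\psi_0\|}\le e^{2\|Y\|}\|\bar\Delta\psi_0\| .
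$$
The square of $\|\bar\Delta\psi_0\|$ is the left side of (i). So (5.10) proves (i).

For (ii), rotate the phase of $\psi$ so that $\langle\bar\Delta\rangle>0$, and use it as a trial vector in the field $\gamma$. This gives
$$
2\gamma L^2p_{\gamma,L}\ge2\gamma L^2(1-C\tau_1)\varphi_0\sqrt\rho-O(1),
$$
which is the lower bound. A ground state in the field has $\langle H\rangle-E_0\le C\gamma L^2$. Apply (3.3) with $\Omega=\Gamma$, and compare $\bar\Delta$ with the cell spins as in (5.10). This gives the upper bound, with relative error $CT^{-1/4}$.

For (iii), the density estimate was obtained in the proof of (3.3), and we take $\Omega=\Gamma$ and $I=0$ there. The energy estimates follow from Lemma 3.1 and from Lemma 3.2 with $w=\lambda=1$.

Since $\tau_1$ can be arbitrarily small and $T$ arbitrarily large, Theorem 1.1 is proved. ∎

## Appendix A. An inequality for stable polynomials

Let $Q$ be a homogeneous multi-affine polynomial with nonnegative coefficients and $Q(1,\dots,1)=1$. Suppose that $Q$ has no zeros on the product of right half-planes. It is then the generating function of a homogeneous strongly Rayleigh random vector $X\in\{0,1\}^n$.

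We use three known facts.

1. Conditioning on coordinates preserves this class [BBL].
2. The numbers $c_{ij}=-\operatorname{Cov}(X_i,X_j)$ are nonnegative for $i\ne j$ [BBL].
3. Given $X_i=0$ and given $X_i=1$, the laws of the remaining coordinates can be coupled so that they differ in exactly one coordinate [PP, Proposition 2.2].

Homogeneity gives $\operatorname{Var}(u\cdot X)=\sum_{i<j}c_{ij}(u_i-u_j)^2$.

**Lemma A.1.** *For each $i$, let $y_i$ be either $X_i$ or $1-X_i$. Let $u:\mathbb R/2\pi\mathbb Z\to[-1,1]$ have Lipschitz constant at most $1/t$, where $t\le1$. There are absolute constants such that, for all angles $\theta_i$ and all $0<\kappa\le ct^2$,*
$$
\log|Q(e^{i\theta})|\le-\kappa\operatorname{Var}\Big(\sum u(\theta_i)X_i\Big)+\frac12\log\mathbb E\exp\Big(C\kappa^2\sum y_i\Big).
$$

*Proof.* *Step 1: a short arc.* Suppose that all $\theta_i$ lie in an interval of length $\pi/4$. We claim that
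$$
\log|Q(e^{i\theta})|\le-c\operatorname{Var}(\theta\cdot X).\tag{A.1}
$$
Put $\pi_i=z_i\partial_iQ/Q$ and $\tau_j=(s-\theta_j)_+$. By homogeneity,
$$
\frac d{ds}\log|Q(e^{i\min(\theta,s)})|=-\sum_{\theta_i>s}\operatorname{Im}\pi_i(e^{-i\tau}).
$$
We may ignore deterministic coordinates. For $\theta_i>s$ we have $\pi_i=1/(1+\zeta_i)$, where $\zeta_i=Q|_{z_i=0}/\partial_iQ$. By stability and homogeneity, $\zeta_i$ lies in the closed sector spanned by its arguments whenever that sector has opening less than $\pi$.

Hence $G(\omega)=\log\pi_i(e^{-\omega\tau})$ is real on the real axis and satisfies $0\le\operatorname{Im}G\le\pi$ for $0\le\operatorname{Im}\omega\le3$. Moreover $\operatorname{Im}G(i)\le\pi/4$. The Poisson formula for a half-disc gives $\operatorname{Im}G(i)\ge cG'(0)$ and $|G(i)-G(0)|\le C$. Thus
$$
\operatorname{Im}\pi_i(e^{-i\tau})\ge c\sum_jc_{ij}\tau_j .
$$
Integration over $s$ proves (A.1).

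*Step 2: two arcs.* Divide the circle into $64$ arcs of length $w=\pi/32$, and write $u_i=u(\theta_i)$. There is a pair of arcs, possibly equal, whose index set $J$ satisfies
$$
\sum_{i<j\in J}c_{ij}(u_i-u_j)^2\ge c\operatorname{Var}(u\cdot X).
$$
Condition on $S=X|_{J^c}$, and let $Q_S$ be the conditional generating function.

If the centers of the arcs are at least $6w$ apart, rotate the second arc until they are $3w$ apart. This can only increase $|Q_S|$. Indeed, regard $Q_S$ as a polynomial in the common multiplier of the second arc. Its zeros lie within angle $w$ of the negative axis, so each linear factor increases in modulus.

In either case (A.1) now applies, and the angles dominate the differences of $u$ up to a factor $ct$. We obtain
$$
|Q(e^{i\theta})|\le\mathbb E\,e^{-ct^2V(S)},\qquad V(S)=\operatorname{Var}\Big(\sum_{i\in J}u_iX_i\,\Big|\,S\Big).
$$
By the total covariance formula and fact 2, conditioning on one further coordinate increases each $c_{ij}$ in mean. Therefore $\mathbb EV\ge c\operatorname{Var}(u\cdot X)$.

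*Step 3: concentration.* Suppose that $S,S'$ differ in one coordinate. By stability and homogeneity, one of $Q_S/Q_{S'}$ and its inverse has nonnegative real part on the right half-planes.

Suppose instead that they differ by an exchange of two coordinates. If one of the two intermediate configurations has positive probability, we pass through it. Otherwise $z_kQ_S+z_lQ_{S'}$ is stable, which forces $Q_S/Q_{S'}$ to be constant.

In all cases $\log(Q_S/Q_{S'})(e^{\omega u})$ has imaginary part bounded by $\pi$ for $|\operatorname{Im}\omega|<\pi/2$. Its second derivative at $0$ is $V(S)-V(S')$, which is therefore bounded by an absolute constant.

Reveal the coordinates of $S$ one at a time. By fact 3, the martingale increments of $V$ have the form $d_k=D_k(y_k-p_k)$. Here $p_k$ is the conditional mean of $y_k$, and $D_k$ is predictable with $|D_k|\le C$. For small $\kappa$ and a suitable $C'$, direct expansion gives
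$$
\mathbb E\big[e^{-2\kappa d_k-C'\kappa^2y_k}\,\big|\,\text{past}\big]\le1 .
$$
By the Cauchy–Schwarz inequality,
$$
\mathbb E\,e^{-\kappa(V-\mathbb EV)}\le\Big(\mathbb E\,e^{C'\kappa^2\sum y_i}\Big)^{1/2}.
$$
Combine this with Step 2 and rescale $\kappa$ by a constant. ∎

## Notation

| Symbol | Meaning | Reference |
|---|---|---|
| $\mu_c,\varphi,\mathsf t,\nu,\rho$ | threshold, pair wave function, pair hopping, excess chemical potential, pair density | §1.2 |
| $b_y,\ h_y$ | bound pair annihilator, local energy | §2.1 |
| $\ell,T,M,I$ | cell side, box parameter, pairs per cell, scaled excess energy | §3 |
| $S_x,\ Y,\ \hbar$ | cell spin, source operator, commutator error | §3.3 |
| $F_\Theta,\ \mathcal L$ | generating function, its phase Laplacian | §4 |
| $\mathsf C,\ \overline{\mathsf C},\ \mathsf A$ | bounds on spin differences and on the modulus | §5 |
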